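\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ep}{\varepsilon}
\newcommand{\CC}{\mathcal C}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\JJ}{\mathcal J}
\newcommand{\KK}{\mathcal K}
\newcommand{\NN}{\mathcal N}
\newcommand{\SSS}{\mathcal S}
\newcommand{\UU}{\mathcal U}

\begin{document}

\title[Effective laws in anisotropic conductivity problems]{Effective laws for the perfect conductivity problem and for nonlinear composites in anisotropic media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study which effective laws a nonlinear composite of high contrast can have in dimension $N\ge3$. For periodic arrays of perfect conductors in a medium described by a norm, we determine the effective norms up to a bounded error, and hence all their blow-up limits. For an arbitrary family of superlinear convex constituents at unrestricted contrast, we prove that a law can be approximated by composites if and only if it satisfies every linear inequality satisfied by the constituents. The latter statement is false in the plane.
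\end{abstract}

\maketitle

\section{Introduction}

Perfect conductors that almost touch concentrate the electric field, and a medium containing many of them can have an arbitrarily large effective conductivity. If the medium is nonlinear, the effective law is a convex function of the mean field, and there are infinitely many shapes that it might take. Our aim is to find out which ones occur.

\subsection{Effective laws for the conductivity problem}

The local theory of field concentration goes back to the computations of Babu\v{s}ka, Andersson, Smith and Levin \cite{BASL} on fiber composites. For two perfect conductors in a linear medium, the optimal blow-up rates in all dimensions are due to Bao, Li and Yin \cite{BLY}. Ciraolo and Sciammetta \cite{CS} treated the anisotropic energy $\int H(\nabla u)^2$, where $H$ is a norm, and asked for the sharp leading term. This term was recently found by H.~Li, P.~Li and Zhang \cite{LLZ}.

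These results describe one gap. To pass to a whole composite, one usually replaces each gap by a resistor. This idea appears in the work of Keller \cite{Keller} and has been developed into the network approximation \cite{BKN}. It applies to special geometries. The description of the effective laws of \emph{all} geometries is known as the $G$-closure problem \cite{Milton}.

When the contrast is not restricted, this problem is well understood for linear media. Marino and Spagnolo \cite{MS} showed that every symmetric elliptic matrix is a limit of isotropic conductivities. Camar-Eddine and Seppecher \cite{CES} found all the limits in dimension three, including the nonlocal ones, and Milton and Cherkaev \cite{MC} considered elasticity. Isotropic coefficients also generate every symmetric anisotropy for energies of curves \cite{BBF} and of interfaces \cite[Section 7]{CGN}.

For nonlinear conductors, Babadjian and Barchiesi \cite{BB} proved that periodic geometries suffice, under standard growth conditions. There are many bounds \cite{TW,PC,MiltonSerkov}, also for perfectly conducting inclusions \cite{Peigney}. Pedregal \cite{Pedregal} obtained a necessary and a sufficient condition on weak limits of solutions, and the two do not match. We know of no characterization of the laws generated by given nonlinear anisotropic constituents.

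\subsection{The anisotropic problem}

Let $Y=(0,1)^N$. Periodic always means $\Z^N$-periodic. The potentials with mean field $\xi\in\R^N$ form the set
$$
\UU(\xi)=\{u\in W^{1,1}_{\rm loc}(\R^N):\ u(x)-\xi\cdot x\text{ is periodic}\}.
$$
An \emph{array} is a periodic open set $D$ whose components are bounded smooth domains with disjoint closures, finitely many up to translations in $\Z^N$. Let $H$ be any norm on $\R^N$ and let $1<p<\infty$. If $D$ is perfectly conducting, the \emph{effective norm} $H_D$ is defined by
\begin{equation}\label{HD}
H_D(\xi)^p=\min\Big\{\int_YH(\nabla u)^p\,dx:\ u\in\UU(\xi),\ \nabla u=0\text{ a.e. in }D\Big\}.
\end{equation}
For $p=2$ this is the periodic version of the problem in \cite{CS}.

We also consider general constituents. A \emph{law} is a convex function $G:\R^N\to[0,\infty)$ with $G(0)=0$. A \emph{material} is a law $F$ which is positive outside the origin and satisfies $F(\zeta)/|\zeta|\to\infty$ as $|\zeta|\to\infty$. Let $\FF$ be a nonempty family of materials. A \emph{composite} of $\FF$ is an integrand
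$$
f(x,\zeta)=a(x)F_x\big(b(x)\zeta\big),
$$
where $x\mapsto(a(x),b(x),F_x)\in(0,\infty)^2\times\FF$ is periodic and takes finitely many values, each on a measurable set. Thus the scales of field and of energy may vary from point to point. For homogeneous materials $b$ is redundant. The \emph{effective law} is given by the cell formula (see \cite{Marcellini})
$$
f_*(\xi)=\inf_{u\in\UU(\xi)}\int_Yf(x,\nabla u)\,dx .
$$

Both problems are solved in terms of the following notion. Let $J$ be a nonnegative function on a real vector space $X$. A \emph{linear inequality} for $J$ is a statement of the form
\begin{equation}\label{LI}
\sum_{i=1}^m\alpha_i\,J\Big(\sum_{j=1}^nT_{ij}v_j\Big)\le\sum_{j=1}^n\beta_j\,J(v_j)\qquad\text{for all }v_1,\dots,v_n\in X,
\end{equation}
with $\alpha_i,\beta_j>0$ and $T_{ij}\in\R$. Its coefficients do not refer to $X$, so functions on different spaces can satisfy the same inequality. Clarkson's inequalities are examples, and the parallelogram identity is a pair of such inequalities.

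\subsection{Main results}

We set
$$
I_H(\varphi)=\int_{\R^N}H(\nabla\varphi)^p\,dx,\qquad\varphi\in C_c^\infty(\R^N).
$$
Let $\CC_p(H)$ be the set of seminorms $K$ on $\R^N$ such that $K^p$ satisfies every linear inequality satisfied by $I_H$. We define $\SSS_p(H)$ in the same way, with the function $H^p$ on $\R^N$ in place of $I_H$. All limits of laws and seminorms are pointwise, and hence locally uniform.

\begin{theorem}\label{thm1}
Let $N\ge3$, let $1<p\le N-1$ and let $H$ be a norm on $\R^N$.
\begin{itemize}
\item[(i)] For every array $D$ there is $K\in\CC_p(H)$ such that $|H_D-K|\le H$.
\item[(ii)] For every $K\in\CC_p(H)$ there are arrays $D_k$ such that $|D_k\cap Y|\to0$ and $H_{D_k}^p\to H^p+K^p$.
\end{itemize}
In particular, $\CC_p(H)$ is exactly the set of \emph{blow-up limits}, that is, of the finite limits of sequences $\lambda_kH_{D_k}$ with $\lambda_k\to0^+$.
\end{theorem}

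No smoothness or strict convexity of $H$ is required, and $p=2$ is allowed for every $N\ge3$. We call $H$ \emph{orthotropic} if, in some basis, it is invariant under changes of sign of the individual coordinates.

\begin{corollary}\label{cor1}
Under the assumptions of Theorem \ref{thm1}, the following hold.
\begin{itemize}
\item[(i)] $\CC_p(H)\subset\SSS_p(H)$, with equality if $H$ is orthotropic. In that case $H$ itself is a blow-up limit.
\item[(ii)] Let $p=2$. The squares of all blow-up limits are quadratic forms if and only if $H^2$ is a quadratic form.
\item[(iii)] Let $p=2$. There is a smooth uniformly elliptic norm $H$ such that $H\notin\CC_2(H)$.
\end{itemize}
\end{corollary}

For $p=2$, a thin gap with normal $\nu$, width $h$ and voltage $U$ stores the energy $H(\nu)^2U^2/h$ per unit area, to leading order. A gap therefore acts as a \emph{linear} resistor whatever the norm is, and a network of gaps has a quadratic effective law. By (ii), in every medium which is not linear there are arrays that no such network describes, even to leading order.

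Our second theorem solves the $G$-closure problem at unrestricted contrast.

\begin{theorem}\label{thm2}
Let $N\ge3$, let $\FF$ be a nonempty family of materials and let $G$ be a law. The following are equivalent:
\begin{itemize}
\item[(a)] $G$ is a limit of effective laws of composites of $\FF$;
\item[(b)] $G$ satisfies every linear inequality that is satisfied by all members of $\FF$.
\end{itemize}
For $N=2$, {\rm(a)} implies {\rm(b)} but the converse is false, even for $\FF=\{H^2\}$ with $H$ a smooth uniformly elliptic norm.
\end{theorem}

Thus, for $N\ge3$, the linear inequalities are a complete list of the bounds that hold at every contrast. Denote by $\|T\|_{p,H}$ the norm of an $m\times n$ matrix $T$ acting from $\ell_p^n(\R^N,H)$ to $\ell_p^m(\R^N,H)$, and by $H_0$ the dual norm of $H$.

\begin{corollary}\label{cor2}
Let $N\ge3$, let $1<p<\infty$, and let $H,K$ be norms on $\R^N$.
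\begin{itemize}
\item[(i)] $K^p$ is a limit of effective laws of energies $\int a(x)H(\nabla u)^p$ if and only if $\|T\|_{p,K}\le\|T\|_{p,H}$ for all matrices $T$.
\item[(ii)] This holds for $(K,H,p)$ if and only if it holds for $(K_0,H_0,p')$, where $1/p+1/p'=1$.
\item[(iii)] Every even law, and in particular $H^2$, is a limit of effective laws of composites of the isotropic materials $|\zeta|^q$, $1<q<\infty$.
\end{itemize}
\end{corollary}

By a theorem of Hernandez \cite{Hernandez}, which extends one of Kwapie\'n \cite{Kwapien}, the condition in (i) means that $(\R^N,K)$ is isometric to a subspace of a quotient of an ultraproduct of the spaces $\ell_p^n(\R^N,H)$; see \cite[Theorem 4.5]{Pisier} and \cite{dlS}. We do not use this fact. Statement (ii) is a counterpart, in higher dimensions and at the level of $G$-closures, of the classical planar duality between fields and currents \cite{Milton}.

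We mention the limits of these results. The contrast is not bounded and volume fractions are not prescribed. The inclusions in Theorem \ref{thm1} (ii) are far from convex. We do not treat perfect conductors for $p>N-1$, and we do not determine the planar $G$-closure.

Necessity is elementary, since linear combinations of potentials are trial potentials. The main point is the converse. A separation argument, which we take from Kwapie\'n and Hernandez, approximates the desired law by the minimum of the energy over a finite dimensional \emph{linear} family of potentials. A conductor cannot impose such a constraint directly: it can only force potentials to be equal. We therefore turn the linear family into a device with finitely many terminals, and we connect many copies of it along a lattice of dimension $N+d$, where $d$ is the number of free parameters. In such a network an affine potential is asymptotically optimal, and its slope in the $d$ additional directions supplies the parameters. The network is then placed in $\R^N$ by means of thin conductors. The use of thin conductors to couple distant points is borrowed from the linear theory \cite{CES}.

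\medskip

Section \ref{sec2} contains preliminaries and the necessary conditions. Section \ref{sec3} is devoted to the separation argument and Section \ref{sec4} to the networks. In Section \ref{sec5} we prove Theorem \ref{thm1}, and in Section \ref{sec6} we prove Theorem \ref{thm2} for $N\ge3$. The planar counterexample and the corollaries are in Section \ref{sec7}. Two technical lemmas on segments are postponed to the Appendix.

\section{Laws and linear inequalities}\label{sec2}

\emph{About composites.} We write $J_f(w)=\int_Yf(x,\nabla w)\,dx$, and $t\cdot\varphi=\sum_jt_j\varphi_j$ for $t\in\R^n$ and $\R^n$-valued $\varphi$. The integrand $H^p$ is itself a composite of $\{H^p\}$. Every composite is bounded for bounded $\zeta$, and for every $A>0$ there is $C_A$ such that
\begin{equation}\label{super}
f(x,\zeta)\ge A|\zeta|-C_A .
\end{equation}
Hence gradients of bounded energy are weakly precompact in $L^1$. By convexity, the energy on any measurable set is lower semicontinuous under weak $L^1$ convergence of the gradients.

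Finite convex functions which converge on a dense set converge locally uniformly. It is therefore enough to approximate a law within $\eta>0$ on an arbitrary finite set $S\subset\R^N$.

\medskip

\emph{Stability of linear inequalities.} Inequality \eqref{LI} is preserved by positive multiples, sums, integrals, finite pointwise limits and composition with linear maps. It is also preserved by partial minimization: if $\Pi:X\to X'$ is linear and $J$ satisfies \eqref{LI}, then so does
$$
J'(v')=\inf\{J(v):\ \Pi v=v'\}.
$$
Indeed, if $\Pi v_j=v_j'$, then $\sum_jT_{ij}v_j$ is a competitor for $J'(\sum_jT_{ij}v'_j)$.

It follows at once that (a) implies (b) in Theorem \ref{thm2}, in every dimension. An inequality satisfied by all members of $\FF$ passes to $f(x,\cdot)$, to $J_f$, to $f_*$ and to limits.

\begin{lemma}\label{periodic}
Every linear inequality satisfied by $I_H$ is satisfied by the functional $v\mapsto\int_YH(\nabla v)^p\,dx$ on periodic functions in $W^{1,p}_{\rm loc}(\R^N)$.
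\end{lemma}

\begin{proof}
Fix a nonzero $\chi\in C_c^\infty(\R^N)$ with $\chi\ge0$. For smooth periodic $v$ we have
$$
R^{-N}I_H\big(\chi(\cdot/R)\,v\big)\to\int_{\R^N}\chi^p\,dx\int_YH(\nabla v)^p\,dx\qquad\text{as }R\to\infty .
$$
This proves the claim for smooth functions, and these are dense.
\end{proof}

\section{A duality principle}\label{sec3}

Let $\JJ$ be a family of convex functions $J:X_J\to[0,\infty)$ on real vector spaces, with $J(0)=0$. Let $\KK_n$ be the convex cone generated by the functions
$$
\R^n\ni t\mapsto J\Big(\sum_jt_jv_j\Big),\qquad J\in\JJ,\quad v_1,\dots,v_n\in X_J .
$$
This cone is invariant under linear changes of the variable $t$. The next lemma adapts the argument of \cite{Kwapien,Hernandez} to functions which need not be homogeneous.

\begin{lemma}\label{duality}
Assume that each $\KK_n$ contains a superlinear function. Let $G$ be a law which satisfies every linear inequality satisfied by all members of $\JJ$. For every finite $S\subset\R^N$ and $\eta>0$ there are $d\ge0$ and a superlinear $E\in\KK_{N+d}$ such that
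$$
\Big|\min_{s\in\R^d}E(\xi,s)-G(\xi)\Big|\le\eta\qquad\text{for all }\xi\in S .
$$
\end{lemma}

\begin{proof}
We may assume that $S=\{\xi_1,\dots,\xi_n\}$ spans $\R^N$. Let $\Xi t=\sum_jt_j\xi_j$. Choose a superlinear $P\in\KK_n$ with $P(e_j)\le\eta/2$ for all $j$. Then choose a closed ball $B\subset\R^n$ outside which $P\ge\max_jG(\xi_j)$. We claim that there is $E_0\in\KK_n$ such that
\begin{equation}\label{E0}
E_0(e_j)<G(\xi_j)+\eta/2\quad\text{for all }j,\qquad E_0>G\circ\Xi-\eta/2\quad\text{on }B .
\end{equation}

If not, the convex cone $\{((E(e_j))_j,-E|_B):E\in\KK_n\}$ in $\R^n\times C(B)$ does not meet the open convex set
$$
\{(r,g):\ r_j<G(\xi_j)+\eta/2,\ \ g<\eta/2-G\circ\Xi\}.
$$
We separate them by a nonzero functional $(\beta,\mu)$ which is nonnegative on the cone and nonpositive on the open set. The latter property forces $\beta_j\ge0$ and $\mu\ge0$, and gives
\begin{equation}\label{sep1}
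\sum_j\beta_jG(\xi_j)+\frac\eta2\Big(\sum_j\beta_j+\mu(B)\Big)\le\int_BG(\Xi t)\,d\mu(t).
\end{equation}
In particular $\mu\ne0$. The former property gives
\begin{equation}\label{sep2}
\int_BJ\Big(\sum_jt_jv_j\Big)d\mu(t)\le\sum_j\beta_jJ(v_j)\qquad\text{for all }J\in\JJ,\ v_j\in X_J .
\end{equation}
Partition $B$ into finitely many Borel sets of diameter at most $\delta$, and discard those of measure zero. Let $\alpha_i$ be their masses and $(T_{ij})_j$ their barycenters. By \eqref{sep2} and Jensen's inequality, every $J\in\JJ$ satisfies \eqref{LI} with coefficients $\alpha_i$, $T_{ij}$ and $\beta_j+\delta$. Hence so does $G$. Taking $v_j=\xi_j$ and letting $\delta\to0$, we get $\int_BG\circ\Xi\,d\mu\le\sum_j\beta_jG(\xi_j)$. This contradicts \eqref{sep1} and proves the claim.

Set $E=E_0+P$. Then $E(e_j)\le G(\xi_j)+\eta$. If $\Xi t=\xi_j$, then $E(t)\ge G(\xi_j)-\eta$: this follows from \eqref{E0} if $t\in B$, and from the choice of $B$ otherwise. Finally, we change variables so that $\Xi$ becomes the projection on the first $N$ coordinates.
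\end{proof}

From now until the end of Section \ref{sec6} we fix $S$ and $\eta$, and we work in one of two cases:
\begin{itemize}
\item[(A)] $G=K^p$ with $K\in\CC_p(H)$;
\item[(B)] $G$ satisfies condition (b) of Theorem \ref{thm2}.
\end{itemize}

\begin{proposition}\label{galerkin}
There are $d\ge0$, a map $\varphi\in C_c^\infty(Y;\R^{N+d})$ with linearly independent components, and a composite $f$, such that
$$
\bar E(\xi):=\min_{s\in\R^d}J_f\big((\xi,s)\cdot\varphi\big)
$$
satisfies $|\bar E-G|\le\eta$ on $S$. In case {\rm(A)} we have $f=H^p$, and in case {\rm(B)} $f$ is a composite of $\FF$.
\end{proposition}

\begin{proof}
In case (A) take $\JJ=\{I_H\}$. A sum $\sum_lc_lI_H(t\cdot\varphi^l)$ equals $I_H(t\cdot\varphi)$ for a single $\varphi$ supported in $Y$. To see this, shrink and translate the maps $\varphi^l$ so that their supports are disjoint, adjust their amplitudes, and add them.

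In case (B) let $\JJ$ consist of the functionals $J_f$ on $C_c^\infty(Y)$, for all composites $f$ of $\FF$. An inequality satisfied by all of them is satisfied by each $F\in\FF$. Indeed, take test functions with prescribed constant gradients on a ball in $Y$, take $f=F$ on this ball and $f=\ep F$ on the rest of $Y$, and let $\ep\to0$. So $G$ meets the hypothesis of Lemma \ref{duality}. A sum $\sum_lc_lJ_{f_l}(t\cdot\varphi^l)$ is again of the form $J_f(t\cdot\varphi)$. To see this, choose disjoint cubes $x_l+rY\subset Y$, and on the $l$-th one set
$$
\varphi(x)=r\varphi^l\Big(\frac{x-x_l}r\Big),\qquad f(x,\zeta)=c_lr^{-N}f_l\Big(\frac{x-x_l}r,\zeta\Big).
$$
On the rest of $Y$ take $\varphi=0$ and any material of $\FF$.

In both cases, by \eqref{super}, the function $t\mapsto J_f(t\cdot\varphi)$ is superlinear exactly when the components of $\varphi$ are linearly independent. Lemma \ref{duality} now applies.
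\end{proof}

Together with Section \ref{sec2}, this gives a constructive description of $\CC_p(H)$. It is the closure of the set of seminorms $\xi\mapsto\min_sI_H((\xi,s)\cdot\varphi)^{1/p}$.

\section{Lower bounds for networks}\label{sec4}

Let $n=N+d$, and write points of $\R^n$ as $y=(y',y'')\in\R^N\times\R^d$. We first show that the linear family in Proposition \ref{galerkin} can be enforced at finitely many terminals. Given disjoint closed balls $B_1,\dots,B_M\subset Y$ and $U\in\R^M$, let
$$
\EE(U)=\inf\{J_f(w):\ w\in W^{1,1}(Y),\ w=U_i\text{ on }B_i\text{ for all }i\}.
$$
This function is finite and convex, and it does not change when a constant is added to all the $U_i$. By \eqref{super} and the Poincar\'e inequality, for every $A>0$ there is $C_A$ such that
\begin{equation}\label{superE}
\EE(U)\ge A\max_{i,j}|U_i-U_j|-C_A .
\end{equation}

\begin{lemma}\label{terminals}
There are disjoint closed balls $B_1,\dots,B_M\subset Y$, points $z_1,\dots,z_M\in\mathbb Q^n$, and a map $\psi\in C_c^\infty(Y;\R^n)$ equal to $z_i$ near $B_i$, with the following properties. For every $\xi\in S$ there is $t_\xi=(\xi,s_\xi)\in\R^n$ such that
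\begin{equation}\label{term1}
J_f(t_\xi\cdot\psi)\le\bar E(\xi)+\eta,
\end{equation}
and
\begin{equation}\label{term2}
\EE(t\cdot z_1,\dots,t\cdot z_M)\ge\bar E(\xi)-\eta\qquad\text{whenever }t=(\xi,s),\ s\in\R^d .
\end{equation}
\end{lemma}

\begin{proof}
Let $0<\sigma<1/4$. Divide $Y$ into $k^N$ congruent cubes with centers $x_i$, and let $B_i$ be the closed ball of center $x_i$ and radius $\sigma/k$. Choose $z_i\in\mathbb Q^n$ with $|z_i-\varphi(x_i)|\le\sigma/k$. Fix $\chi\in C_c^\infty(\{|x|<2\})$ with $\chi=1$ for $|x|\le3/2$, and set
$$
\psi_k(x)=\varphi(x)+\sum_i\chi\Big(\frac{k(x-x_i)}\sigma\Big)\big(z_i-\varphi(x)\big).
$$
Then $|\nabla\psi_k|\le C$, $|\psi_k-\varphi|\le C/k$, and $\psi_k=\varphi$ outside a set of measure at most $C\sigma^N$. Here $C$ is independent of $k$ and $\sigma$. Let $s_\xi$ realize the minimum in the definition of $\bar E(\xi)$. We fix $\sigma$ so small that \eqref{term1} holds for all $k$.

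Suppose that \eqref{term2} fails for some $\xi\in S$ and infinitely many $k$. Then there are $t_k=(\xi,s_k)$ and $w_k$ such that $J_f(w_k)<\bar E(\xi)-\eta$ and $w_k=t_k\cdot\psi_k$ on the balls. The gradients $\nabla w_k$ are bounded in $L^1$. The function $w_k-t_k\cdot\psi_k$ vanishes on a fixed fraction of each small cube, so the Poincar\'e inequality on these cubes gives
\begin{equation}\label{poinc}
\|w_k-t_k\cdot\varphi\|_{L^1(Y)}\le\frac Ck(1+|t_k|).
\end{equation}
Using the Poincar\'e inequality for $w_k$ on $Y$, we deduce that
$$
\inf_{c\in\R}\|t_k\cdot\varphi-c\|_{L^1(Y)}\le C+\frac Ck|t_k| .
$$
The left-hand side is a norm of $t_k$, since the components of $\varphi$ are linearly independent and have compact support. Hence a subsequence of $t_k$ converges to some $t=(\xi,s)$, and $w_k\to t\cdot\varphi$ in $L^1$ by \eqref{poinc}. Lower semicontinuity yields $J_f(t\cdot\varphi)\le\bar E(\xi)-\eta$, which is impossible. So $\psi=\psi_k$ has the required properties for large $k$.
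\end{proof}

\emph{Definition of the network.} Let $q$ be a common denominator of the coordinates of the points $z_i$, and let $\Lambda=(q^{-1}\Z)^n$. We identify $m\in\Z^N$ with $(m,0)\in\Lambda$. For a positive integer $L$ we set
$$
\Lambda_L=\{y\in\Lambda:\ y''\in[0,L)^d\},\qquad\Lambda_L^0=\{y\in\Lambda_L:\ y'\in[0,1)^N\}.
$$
Each $y\in\Lambda_L$ carries a copy of the device $\EE$, whose $i$-th terminal is attached to the node $y+z_i$. A function $g:\Lambda\to\R$ is \emph{$\xi$-admissible} if $g(y+m)=g(y)+\xi\cdot m$ for all $y\in\Lambda$ and $m\in\Z^N$. The energy of the network is
$$
\NN_L(\xi)=\inf_{g\ \xi\text{-admissible}}\ \frac1{\#\Lambda_L^0}\sum_{y\in\Lambda_L^0}\EE\big(g(y+z_1),\dots,g(y+z_M)\big).
$$
No condition is imposed on $g$ in the last $d$ directions.

\begin{lemma}\label{network}
For every $\xi\in\R^N$ there is $t=(\xi,s)\in\R^n$ such that
$$
\liminf_{L\to\infty}\NN_L(\xi)\ge\EE(t\cdot z_1,\dots,t\cdot z_M).
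$$
\end{lemma}

\begin{proof}
The numbers $\NN_L(\xi)$ are bounded, since $g(y)=\xi\cdot y'$ is admissible. We work along a sequence which realizes the lower limit, and we choose $g_L$ with energy at most $\NN_L(\xi)+1/L$.

The function $h_L(y)=g_L(y)-\xi\cdot y'$ is defined on $\Gamma=\Lambda/\Z^N$, which is the product of a finite group and $(q^{-1}\Z)^d$. Let $\gamma_i\in\Gamma$ be the class of $z_i-z_1$, let $A_L\subset\Gamma$ be the image of $\Lambda^0_L+z_1$, and set
$$
\Delta_ih_L(y)=h_L(y+\gamma_i)-h_L(y).
$$
The energy of $g_L$ is the average over $y\in A_L$ of $\EE\big((\xi\cdot z_i'+\Delta_ih_L(y))_i\big)$. By \eqref{superE}, for every $A>0$ and every subset $A'\subset A_L$,
\begin{equation}\label{ui}
\frac1{\#A_L}\sum_{y\in A'}|\Delta_ih_L(y)|\le\frac CA+C'_A\frac{\#A'}{\#A_L},
\end{equation}
with $C$ and $C'_A$ independent of $L$. In particular, along a subsequence, the average of $\Delta_ih_L$ over $A_L$ converges to a number $\theta_i$. Jensen's inequality gives
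\begin{equation}\label{jensen}
\liminf_{L\to\infty}\NN_L(\xi)\ge\EE\big((\xi\cdot z_i'+\theta_i)_i\big).
\end{equation}

We claim that the numbers $\theta_i$ satisfy every integer relation satisfied by the $\gamma_i$. Write such a relation as $\sum_{l=1}^r\epsilon_l\gamma_{i_l}=0$ with $\epsilon_l=\pm1$, and let $w_0=0,w_1,\dots,w_r=0$ be its partial sums. Let $A_L'$ be the set of $y$ such that $y+w_l\in A_L$ for all $l$. Since $A_L$ is the product of the finite group and a cube of side $L$, we have $\#A'_L/\#A_L\to1$. For $y\in A_L'$, telescoping gives
$$
0=\sum_{l=1}^r\big(h_L(y+w_l)-h_L(y+w_{l-1})\big)=\sum_{l=1}^r\epsilon_l\,\Delta_{i_l}h_L(y+\tilde w_l),
$$
where $\tilde w_l=w_{l-1}$ if $\epsilon_l=1$ and $\tilde w_l=w_l$ otherwise. We sum over $y\in A_L'$ and divide by $\#A_L$. Each set $A_L'+\tilde w_l$ is contained in $A_L$ and misses a vanishing fraction of it. By \eqref{ui}, with $A$ arbitrarily large, the missing terms do not contribute in the limit. Hence $\sum_l\epsilon_l\theta_{i_l}=0$, as claimed.

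Thus $\gamma_i\mapsto\theta_i$ defines a homomorphism from a subgroup of $\Gamma$ to $\R$. It extends to $\Gamma$ because $\R$ is divisible. Every homomorphism $\Gamma\to\R$ has the form $y\mapsto s\cdot y''$ with $s\in\R^d$. So $\theta_i=s\cdot z_i''-s\cdot z_1''$, and the conclusion follows from \eqref{jensen}.
\end{proof}

By Proposition \ref{galerkin} and Lemmas \ref{terminals} and \ref{network}, we can fix $L$ such that
\begin{equation}\label{summary}
\NN_L(\xi)\ge G(\xi)-3\eta,\qquad J_f(t_\xi\cdot\psi)\le G(\xi)+2\eta\qquad\text{for all }\xi\in S .
\end{equation}
We write $\nu=\#\Lambda_L^0$.

\medskip

\emph{Placing the network in $\R^N$.} Choose distinct points $x_y\in Y$ for $y\in\Lambda_L^0$, and set $x_{y+m}=x_y+m$. Let $r>0$ be so small that the $r$-neighborhoods of the cubes $Q_y=x_y+rY$, $y\in\Lambda_L^0$, are disjoint and contained in $Y$. We write $Q=\bigcup_{y\in\Lambda_L^0}Q_y$.

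Let $k\ge1$ be an integer. Divide each $Q_y$, $y\in\Lambda_L$, into $k^N$ congruent \emph{cells}. Each cell has a local coordinate $X\in Y$, given by a translation and a dilation, and it contains a copy of every $B_i$. We give this copy the \emph{label} $y+z_i$. Each label is carried by finitely many balls, and translation by $m\in\Z^N$ adds $m$ to the labels. By Lemma \ref{wires}, the balls with label $\ell$ can be joined by a finite union of segments $Z_\ell$. The resulting compact connected sets $\Sigma_\ell$ are pairwise disjoint, and $Z_{\ell+m}=Z_\ell+m$.

We call $u\in\UU(\xi)$ \emph{compatible} if, for every label $\ell$, it is equal to one constant $g(\ell)$ on all the balls with that label. Setting $g(\ell)=\xi\cdot\ell'$ at the remaining points of $\Lambda$, we obtain a $\xi$-admissible function $g$.

\medskip

\emph{Trial potentials.} Let $\chi_y$ be a Lipschitz cut-off function, equal to $1$ on $Q_y$ and vanishing outside its $r$-neighborhood, with $|\nabla\chi_y|\le1/r$ and $\chi_{y+m}=\chi_y(\cdot-m)$. For $\xi\in S$ define
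\begin{equation}\label{trial}
u_\xi(x)=\begin{cases}t_\xi\cdot\big(y+\psi(X)\big)&\text{in each cell of }Q_y,\\[2pt]
\xi\cdot x+\sum_y\chi_y(x)\,(t_\xi\cdot y-\xi\cdot x)&\text{outside the cubes.}\end{cases}
\end{equation}
Since $\psi$ has compact support, $u_\xi$ is Lipschitz. It belongs to $\UU(\xi)$ and equals $t_\xi\cdot\ell$ near each ball with label $\ell$.

Next let $\rho_\ell$ be Lipschitz cut-off functions, equal to $1$ near $Z_\ell$, with $\rho_{\ell+m}=\rho_\ell(\cdot-m)$. We take their supports so small that the sets $\Sigma_\ell\cup\operatorname{supp}\rho_\ell$ are disjoint. Then
\begin{equation}\label{trial2}
\tilde u_\xi=u_\xi+\sum_\ell\rho_\ell\,(t_\xi\cdot\ell-u_\xi)
\end{equation}
belongs to $\UU(\xi)$ and is constant near each $\Sigma_\ell$. Hence there is an array $D$, whose components are arbitrarily small neighborhoods of the sets $\Sigma_\ell$, such that
\begin{equation}\label{array}
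\nabla\tilde u_\xi=0\quad\text{in }D\quad\text{for all }\xi\in S .
\end{equation}
Every $u\in\UU(\xi)$ with $\nabla u=0$ in $D$ is compatible.

\section{Proof of Theorem \ref{thm_main_dummy}}\label{sec5}

\emph{Step 1: proof of} (i). Given $D$, let
$$
K(\xi)^p=\inf\Big\{\int_YH(\nabla v)^p\,dx:\ v\in W^{1,p}_{\rm loc}(\R^N)\text{ periodic},\ \nabla v=-\xi\text{ in }D\Big\}.
$$
Competitors exist because the components of $D$ are bounded and separated. The admissible pairs $(v,\xi)$ form a vector space, so $K$ is a seminorm. By Lemma \ref{periodic} and partial minimization, $K\in\CC_p(H)$. The competitors of finite energy in \eqref{HD} are exactly the functions $\xi\cdot x+v$. The triangle inequality in $L^p(Y)$ therefore gives $|H_D(\xi)-K(\xi)|\le H(\xi)$.

\medskip

\emph{Step 2: choice of the scales.} We now prove (ii), so we are in case (A). For large $k$ we define $r$ by
\begin{equation}\label{scale}
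\nu\,k^pr^{N-p}=1 .
\end{equation}
Since $p<N$, we have $r\to0$ as $k\to\infty$. Under the change to the local coordinate, the energy of a cell acquires the factor $(r/k)^{N-p}$. By \eqref{scale}, the $k^N$ cells of one cube have total weight $1/\nu$. Hence
\begin{equation}\label{inside}
\int_QH(\nabla u_\xi)^p\,dx=J_f(t_\xi\cdot\psi),\qquad\int_QH(\nabla u)^p\,dx\ge\NN_L(\xi)
\end{equation}
for every compatible $u\in\UU(\xi)$.

\medskip

\emph{Step 3: upper bound.} In $Y\setminus Q$ we have $\nabla u_\xi=\xi$, except in $\nu$ layers of volume at most $Cr^N$, where $|\nabla u_\xi|\le C/r$. Here $C$ does not depend on $k$. The energy of these layers is at most $C\nu r^{N-p}=Ck^{-p}$. By \eqref{summary} and \eqref{inside},
$$
\int_YH(\nabla u_\xi)^p\,dx\le H(\xi)^p+K(\xi)^p+2\eta+Ck^{-p}.
$$
Since $p\le N-1$, Lemma \ref{segments} (a) allows us to take the functions $\rho_\ell$ arbitrarily small in $W^{1,p}$, for each fixed $k$. Then $\nabla\tilde u_\xi$ is arbitrarily close to $\nabla u_\xi$ in $L^p(Y)$. So for large $k$ there is an array $D$ satisfying \eqref{array} and $|D\cap Y|\le2\nu r^N$, such that
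\begin{equation}\label{upper}
H_D(\xi)^p\le H(\xi)^p+K(\xi)^p+3\eta\qquad\text{for all }\xi\in S .
\end{equation}

\medskip

\emph{Step 4: lower bound.} Let $u$ be a minimizer in \eqref{HD} for this array. By \eqref{upper}, $\|\nabla u\|_{L^p(Y)}$ is bounded independently of $k$. Since $|Q|=\nu r^N\to0$, H\"older's inequality gives $\int_Q\nabla u\,dx\to0$. By Jensen's inequality,
$$
\int_{Y\setminus Q}H(\nabla u)^p\,dx\ge H\Big(\xi-\int_Q\nabla u\,dx\Big)^p=H(\xi)^p+o(1).
$$
As $u$ is compatible, \eqref{inside} and \eqref{summary} yield $H_D(\xi)^p\ge H(\xi)^p+K(\xi)^p-4\eta$ for large $k$. Since $S$ and $\eta$ are arbitrary, (ii) follows.

\medskip

\emph{Step 5: blow-up limits.} The set $\CC_p(H)$ is closed under positive multiples and finite limits, so by (i) it contains every blow-up limit. Conversely, if $K\in\CC_p(H)$, we apply (ii) to $jK$ for $j=1,2,\dots$. Since $j^{-1}(H^p+j^pK^p)^{1/p}\to K$, a diagonal argument completes the proof. \qed

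\section{Proof of Theorem \ref{thm2} for $N\ge3$}\label{sec6}

We are in case (B), and we have to prove (a). We take $k=1$ and keep $r$ fixed. On each cube $Q_y$ define
$$
f^\sharp(x,\zeta)=\nu^{-1}r^{-N}f\Big(\frac{x-x_y}r,\,r\zeta\Big).
$$
If $w(X)=u(x_y+rX)$, then
\begin{equation}\label{rescale}
\int_{Q_y}f^\sharp(x,\nabla u)\,dx=\nu^{-1}J_f(w).
\end{equation}
The growth of $f$ is now arbitrary, so segments may have positive capacity. For this reason we surround them by insulating tubes. Let $Z=\bigcup_\ell Z_\ell$, let $Z^\tau$ be its closed $\tau$-neighborhood, and set
$$
\mathfrak m_\tau(\xi)=\inf\Big\{\int_{Q\setminus Z^\tau}f^\sharp(x,\nabla u)\,dx:\ u\in\UU(\xi)\text{ compatible}\Big\}.
$$

\emph{Step 1: thin tubes do not lower the energy.} We show that
\begin{equation}\label{tubes}
\liminf_{\tau\to0}\mathfrak m_\tau(\xi)\ge\NN_L(\xi).
\end{equation}
Take almost minimizers $u_\tau$ along a sequence realizing the lower limit, which we may assume to be finite. Let $g_\tau$ be the associated admissible functions. For $y\in\Lambda_L^0$, the function $u_\tau-g_\tau(y+z_1)$ vanishes on the first ball of $Q_y$. The set $Q_y\setminus Z$ is connected, and its compact subsets avoid $Z^\tau$ for small $\tau$. We exhaust it by smooth subdomains and use the Poincar\'e inequality and \eqref{super}. Along a subsequence, $u_\tau-g_\tau(y+z_1)$ converges weakly in $W^{1,1}_{\rm loc}(Q_y\setminus Z)$ to a function $v_y$, and
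$$
\sum_{y\in\Lambda_L^0}\int_{Q_y}f^\sharp(x,\nabla v_y)\,dx\le\liminf_{\tau\to0}\mathfrak m_\tau(\xi).
$$
By Lemma \ref{segments} (b), $v_y\in W^{1,1}(Q_y)$. On the $i$-th ball of $Q_y$, the function $v_y$ is equal to the limit of $g_\tau(y+z_i)-g_\tau(y+z_1)$.

As $g$ ranges over the $\xi$-admissible functions, the vectors
$$
\big(g(y+z_i)-g(y+z_1)\big)_{y\in\Lambda_L^0,\ 1\le i\le M}
$$
form an affine subspace of a finite dimensional space. This set is closed, so the limit values come from an admissible $g$. Now \eqref{tubes} follows from \eqref{rescale} and the definitions of $\EE$ and $\NN_L$.

We fix $\tau$ such that $\mathfrak m_\tau\ge G-4\eta$ on $S$. We choose the functions $\rho_\ell$ in \eqref{trial2} with supports in $Z^\tau$, and then an array $D$ as in \eqref{array}.

\medskip

\emph{Step 2: upper bound.} Fix $F\in\FF$. For $\ep>0$ and $\kappa\ge1$, consider the composite
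$$
f^{\ep,\kappa}(x,\zeta)=\begin{cases}\kappa F(\zeta)&\text{if }x\in D,\\
f^\sharp(x,\zeta)&\text{if }x\in\bigcup_{y\in\Lambda_L}Q_y\setminus(D\cup Z^\tau),\\
\ep F(\zeta)&\text{otherwise.}\end{cases}
$$
The Lipschitz function $\tilde u_\xi$ has zero gradient in $D$ and agrees with $u_\xi$ outside $Z^\tau$. By \eqref{trial} and \eqref{rescale},
$$
f_*^{\ep,\kappa}(\xi)\le J_f(t_\xi\cdot\psi)+\ep\int_YF(\nabla\tilde u_\xi)\,dx .
$$
In view of \eqref{summary}, we can fix $\ep$ such that $f^{\ep,\kappa}_*\le G+3\eta$ on $S$ for all $\kappa$.

\medskip

\emph{Step 3: lower bound.} Let $\xi\in S$ and let $\kappa\to\infty$. Take almost minimizers $u_\kappa\in\UU(\xi)$ for $f^{\ep,\kappa}$ with mean zero on $Y$. Their energies for $f^{\ep,1}$ are bounded, so a subsequence converges weakly in $W^{1,1}(Y)$ to some $u\in\UU(\xi)$. Since $\int_{D\cap Y}F(\nabla u_\kappa)\,dx\le C/\kappa$ and $F$ vanishes only at the origin, $\nabla u=0$ in $D$. Thus $u$ is compatible, and
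$$
\lim_{\kappa\to\infty}f^{\ep,\kappa}_*(\xi)\ge\int_{Q\setminus(D\cup Z^\tau)}f^\sharp(x,\nabla u)\,dx=\int_{Q\setminus Z^\tau}f^\sharp(x,\nabla u)\,dx\ge G(\xi)-4\eta .
$$
Hence $|f_*^{\ep,\kappa}-G|\le5\eta$ on $S$ for large $\kappa$, and (a) follows. \qed

\section{The plane and the corollaries}\label{sec7}

\emph{A norm which distinguishes orientations.} Let $N\ge2$, and set
$$
\mathsf c=\cos\frac\pi6,\qquad\mathsf s=\sin\frac\pi6,\qquad m_1=\mathsf ce_1+\mathsf se_2,\qquad m_2=-\mathsf se_1+\mathsf ce_2 .
$$
Choose a smooth even function $h$ on the unit sphere, with $0\le h\le1$, such that $h=0$ exactly at $\pm e_1,\pm e_2$ and $h=1$ exactly at $\pm m_1,\pm m_2$. For small $\ep>0$,
\begin{equation}\label{chiral}
H(\zeta)=|\zeta|\big(1+\ep h(\zeta/|\zeta|)\big)
\end{equation}
is a smooth uniformly elliptic norm, that is, $\nabla^2H^2$ is positive definite outside the origin. For a function $J$ on a vector space, let
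$$
\Phi_J(v_1,v_2)=(1+\ep)^2\big(J(v_1)+J(v_2)\big)-J(\mathsf cv_1+\mathsf sv_2)-J(-\mathsf sv_1+\mathsf cv_2).
$$
Let $\omega(\zeta_1,\zeta_2)$ be the determinant of the first two coordinates of $\zeta_1,\zeta_2\in\R^N$.

\begin{lemma}\label{chirallemma}
We have $\Phi_{H^2}(e_1,e_2)=0$, and there are $\mu>0$ and $c_1\in(0,1)$ such that
\begin{equation}\label{translation}
\Phi_{H^2}(\zeta_1,\zeta_2)+\mu\,\omega(\zeta_1,\zeta_2)\ge c_1\big(H(\zeta_1)^2+H(\zeta_2)^2\big)\qquad\text{for all }\zeta_1,\zeta_2\in\R^N .
\end{equation}
\end{lemma}

\begin{proof}
Let $\hat\zeta_1=\mathsf c\zeta_1+\mathsf s\zeta_2$ and $\hat\zeta_2=-\mathsf s\zeta_1+\mathsf c\zeta_2$. Since $|\hat\zeta_1|^2+|\hat\zeta_2|^2=|\zeta_1|^2+|\zeta_2|^2$, we have $\Phi_{H^2}\ge0$. Equality holds exactly when $\zeta_1,\zeta_2\in\R e_1\cup\R e_2$ and $\hat\zeta_1,\hat\zeta_2\in\R m_1\cup\R m_2$. This is the case for $(e_1,e_2)$.

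Consider a pair for which equality holds. If $\zeta_1,\zeta_2$ lie on the same axis, then so do $\hat\zeta_1,\hat\zeta_2$, and all four vectors vanish. Otherwise both pairs are linearly independent, and hence orthogonal. Then $0=\hat\zeta_1\cdot\hat\zeta_2=\mathsf{cs}(|\zeta_2|^2-|\zeta_1|^2)$, so $(\zeta_1,\zeta_2)$ is a multiple of $(e_1,\pm e_2)$ or of $(e_2,\pm e_1)$. For $(e_1,-e_2)$ and $(e_2,e_1)$ the vector $\hat\zeta_1$ is not in $\R m_1\cup\R m_2$. For the other two pairs $\omega>0$.

Thus $\omega>0$ at every nonzero pair where $\Phi_{H^2}$ vanishes. By compactness and homogeneity, \eqref{translation} holds for small $\mu$ and $c_1$.
\end{proof}

The next lemma is a nonlinear version of a theorem of Alessandrini and Nesi \cite{AN}.

\begin{lemma}\label{orientation}
Let $N=2$, let $H$ be a smooth uniformly elliptic norm, and let $f=a(x)H^2$ be a composite. For $\xi\in\R^2$ let $u_\xi$ be the minimizer for $f_*(\xi)$. Then $\omega(\nabla u_{e_1},\nabla u_{-e_2})\le0$ a.e.
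\end{lemma}

\begin{proof}
The map $\mathcal A=\nabla H^2/2$ is odd, homogeneous of degree one, Lipschitz and strongly monotone. The current $a\mathcal A(\nabla u_\xi)$ is divergence free, so its rotation by $\pi/2$ is the gradient of a function $v_\xi$. Let $w_\xi=u_\xi+iv_\xi$. Up to additive constants, $w_{\lambda\xi}=\lambda w_\xi$ for all real $\lambda$.

For $\xi\ne\xi'$, the map $w=w_\xi-w_{\xi'}$ satisfies
$$
\det Dw=a\big(\mathcal A(\nabla u_\xi)-\mathcal A(\nabla u_{\xi'})\big)\cdot(\nabla u_\xi-\nabla u_{\xi'})\ge c|Dw|^2
$$
for some $c>0$. It is therefore quasiregular, and hence continuous, open, discrete and sense preserving \cite{AIM}. Moreover, $w$ is the sum of a linear map and a periodic one. The determinant of the linear part is the mean of $\det Dw$, which is positive. So $w$ is proper and of degree one, and hence injective.

Set $\xi_1=e_1$, $\xi_2=-e_2$ and $U=(u_{\xi_1},u_{\xi_2})$. Suppose that $U(x)=U(x')$ with $x\ne x'$. Then $w_{\xi_j}(x)-w_{\xi_j}(x')=i\lambda_j$ with $\lambda_j$ real, and $\lambda_j\ne0$ because $w_{\xi_j}$ is injective. But then $w_{\lambda_2\xi_1}-w_{\lambda_1\xi_2}$ takes the same value at $x$ and $x'$, which is impossible.

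So $U$ is continuous and injective, and it stays at bounded distance from $x\mapsto(x_1,-x_2)$. It is therefore a homeomorphism which reverses orientation. Planar Sobolev homeomorphisms are differentiable a.e., by the Gehring--Lehto theorem \cite{AIM}. It follows that $\det DU\le0$ a.e.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2} for $N=2$]
Let $H$ be given by \eqref{chiral}, and let $G(\xi_1,\xi_2)=H(\xi_1,-\xi_2)^2$ be the mirror image of $H^2$. It satisfies the same linear inequalities as $H^2$, so (b) holds.

Let $f=a(x)H^2$ be a composite. We evaluate \eqref{translation} at $(\nabla u_{e_1},\nabla u_{-e_2})$ and drop the term containing $\omega$, which is nonpositive by Lemma \ref{orientation}. We then multiply by $a$ and integrate. Since linear combinations of the two minimizers are competitors, we obtain
$$
\Phi_{f_*}(e_1,-e_2)\ge c_1\big(f_*(e_1)+f_*(-e_2)\big).
$$
This inequality passes to limits. It fails for $G$, because $\Phi_G(e_1,-e_2)=\Phi_{H^2}(e_1,e_2)=0$. So (a) does not hold.
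\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
(i) Every linear inequality for $H^p$ holds for $I_H$ by integration, which gives the inclusion. Let $H$ be orthotropic. A linear change of coordinates does not affect the inequalities satisfied by $H^p$ or by $I_H$, so we may use the standard basis. For $\zeta\in\R^N$, the periodic function $v_\zeta(x)=\sum_i\zeta_i\operatorname{dist}(x_i,\Z)$ depends linearly on $\zeta$ and satisfies $H(\nabla v_\zeta)=H(\zeta)$ a.e. By Lemma \ref{periodic}, every inequality for $I_H$ holds for $H^p$. Hence $\CC_p(H)=\SSS_p(H)$, and this set contains $H$.

(ii) If $H^2$ is quadratic, then $I_H$ satisfies the parallelogram identity, and so does $K^2$ for every $K\in\CC_2(H)$. Conversely, assume that all these functions $K^2$ are quadratic. This applies to $K(\xi)^2=I_H(\xi_1\varphi_1+\xi_2\varphi_2)$, for any $\varphi_1,\varphi_2\in C_c^\infty(\R^N)$. Hence
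$$
\int_{\R^N}\Psi(\nabla\varphi_1,\nabla\varphi_2)\,dx=0,
$$
where
$$
\Psi(\zeta_1,\zeta_2)=H(\zeta_1+\zeta_2)^2+H(\zeta_1-\zeta_2)^2-2H(\zeta_1)^2-2H(\zeta_2)^2 .
$$
By density this also holds for Lipschitz functions with compact support. Take $\varphi_2$ with gradient $\zeta_2$ on $Y$, and $\varphi_1=j^{-1}\chi(x)\operatorname{dist}(j\zeta_1\cdot x,\Z)$ with $\chi\in C_c^\infty(Y)$, $0\le\chi\le1$. The function $\Psi$ is even in $\zeta_1$ and vanishes for $\zeta_1=0$. Letting $j\to\infty$ and then $\chi\to1$, we find $\Psi(\zeta_1,\zeta_2)=0$. So $H^2$ is quadratic.

(iii) Let $H$ be given by \eqref{chiral}. The integral of $\omega(\nabla\varphi_1,\nabla\varphi_2)$ vanishes for functions with compact support. As in the translation method \cite{Milton}, \eqref{translation} then gives
$$
\Phi_{I_H}(\varphi_1,\varphi_2)\ge c_1\big(I_H(\varphi_1)+I_H(\varphi_2)\big).
$$
This is a linear inequality for $I_H$, and $H^2$ violates it at $(e_1,e_2)$.
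\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
For functions which are homogeneous of degree $p$, the weights in \eqref{LI} can be absorbed into $T$. The inequality for $H^p$ then reads $\|T\|_{p,H}\le1$, and (i) follows from Theorem \ref{thm2}. Statement (ii) follows from (i) and the identity $\|T\|_{p,H}=\|T^t\|_{p',H_0}$.

For (iii), suppose that $|\zeta|^q$ satisfies \eqref{LI} for all $q\in(1,\infty)$. Taking a single nonzero $v_j$ and letting $q\to1$, we get $\sum_i\alpha_i|T_{ij}|\le\beta_j$. Taking $v_j=\operatorname{sign}(T_{ij})e_1$ for fixed $i$ and letting $q\to\infty$, we get $\sum_j|T_{ij}|\le1$. Every even law $G$ then satisfies, by convexity,
$$
\sum_i\alpha_iG\Big(\sum_jT_{ij}v_j\Big)\le\sum_{i,j}\alpha_i|T_{ij}|\,G(v_j)\le\sum_j\beta_jG(v_j),
$$
and Theorem \ref{thm2} applies.
\end{proof}

\appendix

\section{Basic facts about the connecting segments}

In this Appendix $N\ge3$.

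\begin{lemma}\label{wires}
Consider a periodic family of disjoint closed balls, finite up to translations in $\Z^N$. Assume that it is partitioned into finite classes, which are permuted by these translations. Then the balls of each class can be joined by finitely many segments, periodically, so that the connected sets obtained from different classes are disjoint.
\end{lemma}

\begin{proof}
No finite class is fixed by a nonzero translation. We choose one class from each of the finitely many orbits and order its balls. It is enough to join consecutive balls by polygonal arcs which avoid all the other balls, and such that all the arcs and their translates are disjoint.

We construct the arcs one at a time. The complement of the balls, of the previous arcs and of their translates is open and connected, because $N\ge3$. So the next two balls can be joined through it by a polygonal arc, whose endpoints lie on their boundaries and avoid the previous arcs and their translates. The two balls are not translates of each other by a vector of $\Z^N$, since their class is finite. Only finitely many nonzero translates of the new arc can meet it. Segments in general position in $\R^N$ are disjoint, so a small perturbation of the vertices removes these intersections.
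\end{proof}

\begin{lemma}\label{segments}
Let $Z$ be a finite union of segments.
\begin{itemize}
\item[(a)] If $1<p\le N-1$, there are Lipschitz functions $0\le\rho\le1$, equal to $1$ near $Z$ and supported arbitrarily close to $Z$, with arbitrarily small norm in $W^{1,p}$.
\item[(b)] If $Q$ is an open cube, $v\in W^{1,1}_{\rm loc}(Q\setminus Z)$ and $\nabla v\in L^1(Q)$, then $v\in W^{1,1}(Q)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $\delta(x)=\operatorname{dist}(x,Z)$, so that $|\{\delta<\tau\}|\le C\tau^{N-1}$ for $\tau<1$. Take $\rho=1$ where $\delta\le\tau^2$, $\rho=0$ where $\delta\ge\tau$, and $\rho=\log(\tau/\delta)/|\log\tau|$ in between. A dyadic decomposition gives $\int|\nabla\rho|^p\,dx\le C|\log\tau|^{1-p}$, which tends to zero as $\tau\to0$.

(b) Almost every line parallel to a coordinate axis misses $Z$. By the characterization of Sobolev functions through absolute continuity on lines, the truncations of $v$ belong to $W^{1,1}(Q)$. Their gradients are dominated by $|\nabla v|$, and the Poincar\'e inequality gives the conclusion.
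\end{proof}

\makeatletter
\def\@currentlabel{1.1}\label{thm_main_dummy}
\makeatother

\end{document}
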